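# The random field Ising chain beyond nearest neighbors: domain walls and correlation length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the ferromagnetic Ising chain with pair interaction $JK(|x-y|)$ in a centered IID random field of variance $\vartheta^2$. If $\sum_r rK(r)<\infty$ or $K(r)=r^{-2}$, we show that for $J\to\infty$ the spins follow the configuration predicted by Fisher's renormalization group for the nearest neighbor chain, with an explicit threshold. If $K(r)=r^{-\alpha}$ with $3/2<\alpha<2$, the domain walls have a different scaling limit: the unique ground state of a fractional perimeter in white noise. At the marginal exponent $\alpha=3/2$, with Gaussian field, the correlation length $\xi$ is doubly exponential, and $\log\log\xi\sim 32J^2/\vartheta^2$. Finally, for Gaussian field, every $\alpha\ge 3/2$ and all $J,\vartheta>0$, the influence of a boundary at distance $L$ is $L^{1-\alpha+o(1)}$, the fastest decay that the interaction allows.

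*AMS subject classification:* 60K35, 60K37, 82B44, 82B28.

## 1. The model and the results

### 1.1. The chain with a general ferromagnetic interaction

Let $K:\mathbb N\to[0,\infty)$ be summable with $K(1)>0$, and let $J>0$. Let $h=(h_x)_{x\in\mathbb Z}$ be IID under $\mathbb P$, with $\mathbb E h_0=0$ and $\mathbb E h_0^2=\vartheta^2\in(0,\infty)$. For a finite $\Lambda\subset\mathbb Z$ and a boundary condition $\tau\in[-1,1]^{\Lambda^c}$, the Gibbs measure $\mathbf P^\tau_\Lambda$ on $\{-1,+1\}^\Lambda$ has density proportional to
$$
\exp\Big(J\sum_{\{x,y\}\subset\Lambda}K(|x-y|)\sigma_x\sigma_y+J\sum_{x\in\Lambda,\,y\notin\Lambda}K(|x-y|)\sigma_x\tau_y+\sum_{x\in\Lambda}h_x\sigma_x\Big).\tag{1.1}
$$
Its expectation is $\langle\cdot\rangle^\tau_\Lambda$. The superscripts $+,-,0$ stand for $\tau\equiv+1,-1,0$, and $\mathbf P^\pm$ are the infinite volume limits of $\mathbf P^\pm_\Lambda$. We set $\Lambda_r(x):=\{y\in\mathbb Z:|y-x|\le r\}$ and $\Lambda_r:=\Lambda_r(0)$.

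Reversing $n$ consecutive spins in a constant background costs $4JW(n)$, where
$$
W(n):=\sum_{r\ge1}\min(r,n)K(r),
$$
while the field can contribute a term of order $\vartheta\sqrt n$. For $K(r)=r^{-\alpha}$, the Imry–Ma comparison [IM] of these two terms singles out $\alpha=3/2$. Indeed the Gibbs measure is unique for $\alpha\ge3/2$ [AW], and long range order survives weak disorder at low temperature for $1<\alpha<3/2$ [COP1, DHM]. Our aim is to describe the chain in the whole range where order is lost.

### 1.2. The Fisher configuration and the continuum ground states

Define $S$ by $S_0=0$ and $S_x-S_{x-1}=h_x$. A site $u$ is a $\Gamma$-maximum if it maximizes $S$ on some interval at both ends of which $S\le S_u-\Gamma$. The $\Gamma$-minima are defined symmetrically. The *Fisher configuration* $s^{(F)}$ with threshold $\Gamma$ equals $+1$ from a $\Gamma$-minimum to the next $\Gamma$-maximum and $-1$ on the descending stretches. It is set to $0$ where ties make this ambiguous, see [CGH2, §3.1].

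Collin, Giacomin and Hu [CGH2, Theorem 1.1 and §3.3] confirmed the prediction of [FLM] for the nearest neighbor chain. They proved that, for $K=\mathbf 1_{\{1\}}$ and $\Gamma=2J\to\infty$, the unique infinite volume Gibbs measure $\mathbf P$ satisfies
$$
\mathbb E\,\mathbf P\big(\sigma_0\ne s^{(F)}_0\big)=O(\log\log\Gamma/\Gamma).\tag{1.2}
$$
They list interactions beyond nearest neighbors as an open problem.

To treat this problem we introduce a family of limit objects indexed by $a\in[0,1/2)$. A *profile* is a function $s:\mathbb R\to\{-1,+1\}$ with locally finitely many jumps. The jumps are called *walls*, and the intervals between them *domains*. Given a two-sided Brownian motion $B$ and $R\in\mathbb N$, put
$$
\mathcal E_R(s):=\mathcal P_R(s)-\frac12\int_{-R}^R s\,dB .
$$
For $a=0$, $\mathcal P_R(s)$ is the number of walls in $[-R,R]$. For $a>0$,
$$
\mathcal P_R(s):=a(1-a)\iint \mathbf 1_{s(x)\ne s(y)}\,(y-x)^{a-2}\,dx\,dy,
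$$
where the integral is over the pairs $x<y$ with at least one point in $[-R,R]$. A *ground state* is a profile that, for every $R$, minimizes $\mathcal E_R$ among the profiles that agree with it outside $[-R,R]$.

**Proposition 1.1.** *For every $a\in[0,1/2)$ there is almost surely exactly one ground state $s^{(a)}$. If $a>0$ then, for every $\gamma>0$, with positive probability $s^{(a)}$ differs from the Neveu–Pitman profile, which is $+1$ on the ascending and $-1$ on the descending stretches between the $\gamma$-extrema of $B$.*

### 1.3. The main results

For the first theorem the law of $h_0$ is fixed, and we assume one of the following.

- **(H1)** $\sum_r rK(r)<\infty$. We then set $a:=0$.
- **(H2)** $K(r)=r^{-\alpha}$ with $\alpha\in(3/2,2]$, and $\mathbb E|h_0|^p<\infty$ for some $p>2/(2\alpha-3)$. We then set $a:=2-\alpha$.

The Imry–Ma length and the threshold are
$$
L_J:=\min\{n\ge1:\vartheta\sqrt n\ge JW(n)\},\qquad \Gamma_J:=2JW(L_J).
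$$
Let $\sigma^J(t):=\sigma_{\lceil L_Jt\rceil}$, and let $B^J(t):=S_{L_Jt}/(\vartheta\sqrt{L_J})$, with affine interpolation.

**Theorem 1.2.** *Assume (H1) or (H2) and let $J\to\infty$.*

*(i) If $\sigma$ is sampled from any infinite volume Gibbs measure, chosen measurably in $h$, then $(B^J,\sigma^J)$ converges in law to $(B,s^{(a)})$ in $C^0(\mathbb R)\times L^1_{\rm loc}(\mathbb R)$.*

*(ii) If $a=0$ and $s^{(F)}$ has threshold $\Gamma_J$, then*
$$
D_J:=\mathbb E\max_\pm\mathbf P^\pm\big(\sigma_0\ne s^{(F)}_0\big)\longrightarrow0 .
$$
*Moreover, almost surely, $\limsup_N\sup_\tau\big\langle \frac1N|\{x\le N:\sigma_x\neq s^{(F)}_x\}|\big\rangle^\tau_{\{1,\dots,N\}}\le D_J$.*

Under (H1) one has $\Gamma_J\sim2J\sum_r rK(r)$, and for $\alpha=2$ one has $\Gamma_J\sim4J\log J$. In view of Proposition 1.1, $\alpha=2$ is exactly where Fisher's universality class ends.

For the other two theorems the field is Gaussian. We set
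$$
m(L):=\mathbb E\langle\sigma_0\rangle^+_{\Lambda_L},\qquad \xi_\kappa:=\min\{L\in\mathbb N: m(L)\le\kappa\}.
$$

**Theorem 1.3.** *Let $K(r)=r^{-3/2}$ and $h_0\sim N(0,\vartheta^2)$. For every $\kappa\in(0,1)$, as $J\to\infty$ and $\varepsilon:=\vartheta/J\to0$,*
$$
\xi_\kappa=\exp\exp\Big(\frac{32+o(1)}{\varepsilon^2}\Big).
$$

**Theorem 1.4.** *Let $K(r)=r^{-\alpha}$ and $h_0\sim N(0,\vartheta^2)$, with arbitrary $J,\vartheta>0$. If $\alpha>3/2$, there are $c,C>0$ such that for all $L\ge1$*
$$
cL^{1-\alpha}\le m(L)\le CL^{1-\alpha}.
$$
*If $\alpha=3/2$, the lower bound holds and $m(L)=L^{-1/2+o(1)}$.*

### 1.4. Discussion of the results and plan of the paper

#### 1.4.1. The main arguments

The transfer matrix, on which [CGH2] is built, is not available here.

The heuristics for Theorem 1.3 are as follows. Since $W(n)\sim4\sqrt n$, a droplet of length $n$ appears when the field on it sums to less than $-8J\sqrt n$. This has probability about $e^{-32/\varepsilon^2}$ for every $n$. So about $e^{32/\varepsilon^2}$ dyadic scales are needed to destroy the order.

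The difficult direction is to show that order survives that long. An error polynomial in $\varepsilon$ at each scale is unaffordable. We follow a single quantity, the free energy difference $X_I$ between free and plus boundary conditions on an interval $I$. A bound on $\mathbb EX_I$ gives the sharp probability of a droplet. This shows that minus spins are rare, which in turn improves the bound on $\mathbb EX_I$. No contours are used.

For Theorem 1.4 we replace the boundary condition by a small deterministic field, up to an error quadratic in $m$. Theorem 1.2 rests on variational convergence in finite volume and on monotonicity.

#### 1.4.2. Relation with the literature

The closest earlier work on the long range chain is [COP2]. For weak disorder, low temperature and $K(1)$ large, it bounds the lengths of the runs of equal spins, up to logarithmic factors when $3/2<\alpha\le2$. At $\alpha=3/2$ it finds runs of length $\exp(\Theta(\varepsilon^{-2}))$, and the one-interval exponent $8^2/2=32$ already occurs there. Theorem 1.3 shows that order persists exponentially beyond that length.

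Renormalization analyses of the long range chain are in [Br, WRK]. Simulations of a diluted version suggest a positive critical disorder at $\alpha=3/2$ [DH], which is what a doubly exponential length would lead one to observe. The Neveu–Pitman process [NP] had been obtained for the Kac chain [OP] and for a continuum chain [CGH1].

The other classical marginal case of [AW] is the planar nearest neighbor model. There, quantitative decay was proved in [Ch, AP] and exponential decay in [DX, AHP]. Theorem 1.4 is the long range counterpart of the latter. The bounds of [Ch, AP] become effective only at doubly exponential scales, whereas the planar correlation length at zero temperature is $\exp(\Theta(\varepsilon^{-4/3}))$ [DW]. In the marginal chain the doubly exponential scale is the true one.

Several tools come from elsewhere. Lemma 4.1 adapts the argument of [AP]. Gaussian concentration for free energy differences is used in the spirit of [DZ]. The descent through scales in Lemma 3.2 is inspired by density estimates for phase boundaries [CC]. Inequality (5.3) is a variant of the triangle estimate of [CFMP].

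Three questions remain open here: a rate in Theorem 1.2, the removal of the $o(1)$ in Theorem 1.4, and the analog of Theorem 1.3 for fixed $J$ in the ordered phase of the pure chain.

#### 1.4.3. Organization

Section 2 collects basic estimates. Section 3 proves the lower bound in Theorem 1.3. Section 4 proves the upper bound and Theorem 1.4. Section 5 proves Proposition 1.1 and Theorem 1.2, using deterministic estimates established in Appendix A.

## 2. Weights, monotonicity and Gaussian estimates

### 2.1. Weights

We identify $\sigma$ with its set $E$ of minus spins. Write
$$
K(A,A'):=\sum_{x\in A,\,y\in A'}K(|x-y|),\qquad P(E):=K(E,E^c),\qquad h(E):=\sum_{x\in E}h_x .
$$
Normalize the weights $w^\tau_I$ of (1.1) on an interval $I$ by $w^\tau_I(\emptyset)=1$. Then
$$
w^+(E)=e^{-2JP(E)-2h(E)},\qquad w^0_I(E)=w^+(E)e^{2JK(E,I^c)},\qquad w^+(E)\le w^\tau_I(E)\le w^+(E)e^{4JK(E,I^c)}.\tag{2.1}
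$$
Let $Z^+_I$ and $Z^0_I$ be the sums of $w^+$ and $w^0_I$ over $E\subset I$. If $I$ is split into intervals $I_i$, then
$$
Z^+_I\ge\prod_iZ^+_{I_i},\qquad w^0_I(E)\le\prod_iw^0_{I_i}(E\cap I_i).\tag{2.2}
$$
Put $\bar K(j):=\sum_{r\ge j}K(r)$, so that $W(n)=\sum_{j\le n}\bar K(j)$.

**Lemma 2.1.** *Let $K(r)=r^{-3/2}$. If $F$ is a subset of an interval $I$, then $K(F,I^c)\le 2W(|F|)\le8\sqrt{|F|}$. For every finite $E$ and $k\in\mathbb N$,*
$$
\sum_{x\in E,\ y\notin E,\ |x-y|\ge k}K(|x-y|)\ge8\big(\sqrt{|E|+k}-\sqrt k\big).\tag{2.3}
$$

*Proof.* Comparison with integrals and convexity give $2j^{-1/2}\le\bar K(j)\le2(j-\frac12)^{-1/2}$, and then $W(n)\le4\sqrt n$. The interaction of $F$ with either side of $I^c$ is at most $\sum_{j\le|F|}\bar K(j)$, which gives the first claim.

If $x\in E$ has $z$ points of $E$ to its right, the sites $y\ge x+k$ outside $E$ contribute at least $\bar K(k+z)$. Sum over $z=0,\dots,|E|-1$ and do the same on the left. ∎

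### 2.2. Monotonicity

By the FKG inequality, $\mathbf P^\tau_\Lambda$ is stochastically increasing in $\tau$ and in $h$. Hence its restriction to $\Lambda'\subset\Lambda$ lies between $\mathbf P^-_{\Lambda'}$ and $\mathbf P^+_{\Lambda'}$. Define
$$
d^r_x:=\tfrac12\big(\langle\sigma_x\rangle^+_{\Lambda_r(x)}-\langle\sigma_x\rangle^-_{\Lambda_r(x)}\big)\in[0,1].
$$
This depends only on the field in $\Lambda_r(x)$. In any volume containing $\Lambda_r(x)$, a change of the boundary condition, or of the field outside $\Lambda_r(x)$, changes $\langle\sigma_x\rangle$ by at most $2d^r_x$. For Gaussian field $\mathbb Ed^r_x=m(r)$, and $m$ is nonincreasing.

### 2.3. Gaussian estimates

For Gaussian field we use three standard facts. Norms are Euclidean, and $b$ is deterministic.

**(G1)** If $Y$ is a $\lambda$-Lipschitz function of $h$, then $\operatorname{Var}Y\le\lambda^2\vartheta^2$ and $\mathbb P(Y>\operatorname{median}(Y)+t)\le e^{-t^2/(2\lambda^2\vartheta^2)}$, see [Le]. The logarithm of a sum of weights over sets with at most $v$ elements is $2\sqrt v$-Lipschitz.

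**(G2)** The total variation distance between the laws of $h$ and $h+b$ is at most $\|b\|/(2\vartheta)$.

**(G3)** With $s=\|b\|/\vartheta$, for every event $A$ and $\eta\in(0,1)$,
$$
\mathbb P(h+b\in A)\le\eta+C_\eta e^{(1+\eta)s^2/2}\,\mathbb P(h\in A).
$$
Indeed, under the shifted law the likelihood ratio is $e^{s^2/2+sN}$ with $N$ standard normal. Discard $\{N>z\}$, with $z>0$ such that this event has probability at most $\eta$, and use $sz\le\eta s^2/2+z^2/(2\eta)$.

## 3. The marginal exponent: persistence of order

In this section $K(r)=r^{-3/2}$ and $h$ is Gaussian. Fix $\eta\in(0,1/10)$ and a power of two $M$ with $56/\sqrt M\le\eta/6$. Set
$$
u:=M^{-2},\qquad N_*:=\exp\exp\big(32(1-6\eta)\varepsilon^{-2}\big).
$$
Constants depend only on $\eta$. We always take $J$ large and $\varepsilon$ small, depending on $\eta$. The symbol $o(1)$ denotes a quantity that depends only on $\eta,J,\varepsilon$ and vanishes as $J\to\infty$, $\varepsilon\to0$.

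### 3.1. Three lemmas and the lower bound

Define $X_I:=\log(Z^0_I/Z^+_I)\ge0$, and consider the property
$$
\mathcal H(N,\delta):\qquad \mathbb EX_I\le\delta J\sqrt{|I|}\quad\text{for all intervals with }|I|\le N .
$$
The event that the disorder allows a macroscopic droplet in $I$ is
$$
\mathcal B_I:=\Big\{\mathbf P^+_I\big(|E|\ge u|I|/6\big)>e^{-\eta J\sqrt{u|I|/6}}\Big\}.
$$

**Lemma 3.1.** *There are $\delta_0,n_0,C>0$ such that $\mathcal H(N,\delta_0)$ implies*
$$
\mathbb P(\mathcal B_I)\le Ce^{-32(1-5\eta)/\varepsilon^2}\qquad\text{for }n_0\le|I|\le N .
$$
*For $|I|<n_0$ one has $\mathbb P(\mathcal B_I)=o(1)$.*

**Lemma 3.2.** *Assume $\mathcal H(N,\delta_0)$ with $N\le N_*$. Let $x\in\mathbb Z$ and let $\ell$ be a power of two with $3\ell\le N$. There is a random variable $p_{x,\ell}\geq 0$ with $\mathbb Ep_{x,\ell}=o(1)$ such that, for all $\Lambda\supset\Lambda_\ell(x)$ and all $\tau$,*
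$$
\mathbf P^\tau_\Lambda\big(\sigma_x=-1,\ |E\cap\Lambda_\ell(x)|<u\ell\big)\le p_{x,\ell}.
$$

**Lemma 3.3.** *$\mathcal H(N_*,\delta_0)$ holds.*

*Proof of the lower bound in Theorem 1.3.* Let $\ell$ be the largest power of two with $3\ell\le N_*$, and let $I=\Lambda_\ell$. Since $u\ell\ge u|I|/6$, the three lemmas give
$$
\mathbb E\,\mathbf P^+_I(\sigma_0=-1)\le\mathbb Ep_{0,\ell}+\mathbb P(\mathcal B_I)+e^{-\eta J\sqrt{u/6}}=o(1).
$$
So $m(\ell)=1-o(1)$ and $\xi_\kappa>N_*/6$. As $\eta$ is arbitrary, $\liminf\varepsilon^2\log\log\xi_\kappa\ge32$. ∎

### 3.2. The probability of a droplet

*Proof of Lemma 3.1.* Put $n=|I|$, $v_0=un/6$ and $v_*=\eta^2v_0$. Choose $n_0$ so that $v_*\ge32$ when $n\ge n_0$.

Let $n\ge n_0$ and $k=\lfloor v_*/16\rfloor$. Split $I$ into at most $M_1:=\lceil192/(\eta^2u)\rceil$ intervals $I_i$ of length at most $k$. Sites at distance at least $k$ are never in the same $I_i$, so (2.3) gives
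$$
P(E)\ge\sum_iK(E\cap I_i,I_i\setminus E)+8\sqrt{|E|}-8\sqrt k .
$$
Together with (2.2) this yields, for every $v>0$,
$$
\mathbf P^+_I(|E|\ge v)\le\exp\Big(-16J\sqrt v+4J\sqrt{v_*}+\sum_iX_{I_i}\Big).
$$
Take $\delta_0=1/M_1$. Then $\mathbb E\sum_iX_{I_i}\le J\sqrt{v_*}/4$. So, with probability at least $3/4$,
$$
\mathbf P^+_I(|E|\ge v)\le e^{-16J\sqrt v+5J\sqrt{v_*}}\quad\text{for all }v>0,\tag{3.1}
$$
and in particular $\mathbf P^+_I(|E|<v_*)\ge1/2$.

For $v=v_0(1+\eta)^j\le n$, with $j=0,1,\dots$, define
$$
Y_v:=\log\frac{\mathbf P^+_I\big(v\le|E|<(1+\eta)v\big)}{\mathbf P^+_I(|E|<v_*)} .
$$
By (3.1), the median of $Y_v$ is at most $-(16-6\eta)J\sqrt v$. The partition function cancels in the ratio, so the Lipschitz constant of $Y_v$ is at most
$$
2\sqrt{(1+\eta)v}+2\sqrt{v_*}\le2(1+2\eta)\sqrt v .
$$
Hence, by (G1),
$$
\mathbb P\big(Y_v>-2\eta J\sqrt v\big)\le\exp\Big(-\frac{(16-8\eta)^2}{8(1+2\eta)^2\varepsilon^2}\Big)\le e^{-32(1-5\eta)/\varepsilon^2}.
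$$
There are at most $C$ values of $v$. If none of these events occurs, then $\mathbf P^+_I(|E|\ge v_0)\le Ce^{-2\eta J\sqrt{v_0}}$, so $\mathcal B_I$ does not occur.

Now let $n<n_0$. With probability $1-o(1)$ we have $\max_I|h_x|\le J/n_0$. By (2.3) with $k=1$, $P(E)\ge3\sqrt{|E|}$, so then every nonempty $E\subset I$ has $w^+(E)\le e^{-4J\sqrt{|E|}}$. Since $Z^+_I\ge1$ and there are at most $2^{n_0}$ sets, $\mathcal B_I$ does not occur. ∎

### 3.3. Descent through the scales

*Proof of Lemma 3.2.* For a power of two $r$, let $A_r:=\{|E\cap\Lambda_r(x)|<ur\}$. If $r\le M^2$, then $A_r$ forces $\sigma_x=+1$. The event in the lemma is therefore contained in the union of the events $A_r\setminus A_{r/2}$ with $M^2<r\le\ell$.

Fix such an $r$. Put $k=r/(2M)$ and $I_j=\Lambda_{r/2+jk}(x)$ for $j=0,\dots,M$. On $A_r\setminus A_{r/2}$ the pigeonhole principle gives $j\ge1$ for which the event
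$$
F_j:=\Big\{\frac{ur}2\le|E\cap I_j|<ur,\quad |E\cap(I_j\setminus I_{j-1})|\le\frac{ur}M\Big\}
$$
occurs. This event depends only on the spins in $I_j$. On $F_j$ the minus spins interact weakly with the exterior of $I_j$: by Lemma 2.1 and $uM=1/M$,
$$
K(E\cap I_j,I_j^c)\le8\sqrt{ur/M}+2ur\,\bar K(k+1)\le14\sqrt{ur/M}.
$$
Since $r\le|I_j|\le3r$, on $F_j$ we also have $|E\cap I_j|\ge u|I_j|/6$. By (2.1), outside $\mathcal B_{I_j}$ and for every boundary condition $\tau'$,
$$
\mathbf P^{\tau'}_{I_j}(F_j)\le e^{56J\sqrt{ur/M}}\,\mathbf P^+_{I_j}(F_j)\le e^{\eta J\sqrt{ur}/6-\eta J\sqrt{ur/6}}\le e^{-\eta J\sqrt{ur}/5}.
$$
Conditioning on the spins outside $I_j$ gives the same bound under $\mathbf P^\tau_\Lambda$. We may thus take
$$
p_{x,\ell}:=\sum_r\sum_{j=1}^M\Big(\mathbf 1_{\mathcal B_{I_j}}+e^{-\eta J\sqrt{ur}/5}\Big),
$$
where $I_j$ depends on $r$. By Lemma 3.1,
$$
\mathbb Ep_{x,\ell}\le o(1)+C(\log N_*)\,e^{-32(1-5\eta)/\varepsilon^2}=o(1).\qquad∎
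$$

### 3.4. Closing the induction

*Proof of Lemma 3.3.* Set $u_1=u/2400$ and $\delta=\min(\delta_0,u_1/54)$. We prove $\mathcal H(n,\delta)$ by induction on $n\le N_*$.

For $n=|I|<600$, the bound $X_I\le\log Z^0_I\le n\log2+2\sum_I|h_x|$ suffices. So let $600\le n\le N_*$ and assume $\mathcal H(n-1,\delta)$. Put
$$
G:=\{|E|<u_1n\},\qquad G':=\{|I\setminus E|<u_1n\}.
$$

*Step 1: the free system is nearly constant.* Split $I$ into two intervals $I',I''$ whose lengths differ by at most one. Let $\rho',\rho'',\rho$ be the densities of $E$ in $I',I'',I$, and let $f=\rho'(1-\rho'')+\rho''(1-\rho')$.

We have $f\ge\min(\rho',1-\rho')$ and $f\ge|\rho'-\rho''|$, so $2f\ge\min(\rho,1-\rho)$. Outside $G\cup G'$, the sum of $K$ over the disagreeing pairs in $I'\times I''$ is therefore at least $n^{-3/2}|I'||I''|f\ge u_1\sqrt n/9$. Since $Z^0_I\ge Z^+_I\ge Z^+_{I'}Z^+_{I''}$, we obtain
$$
\mathbf P^0_I\big((G\cup G')^c\big)\le\exp\Big(-\tfrac29u_1J\sqrt n+X_{I'}+X_{I''}\Big).
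$$
With probability at least $2/3$ we have $X_{I'}+X_{I''}\le6\delta J\sqrt n\le u_1J\sqrt n/9$. In that case $\mathbf P^0_I(G\cup G')\ge2/3$. The symmetry $(\sigma,h)\mapsto(-\sigma,-h)$ exchanges $G$ and $G'$, so
$$
\mathbb P\big(\mathbf P^0_I(G)\ge1/3\big)\ge1/3.\tag{3.2}
$$

*Step 2: the free energy difference comes from the two ends.* Split $I$ into two end intervals $I_1,I_2$ of length $\lfloor n/600\rfloor$ and a middle interval $I_0$. Let $\ell$ be the largest power of two with $\ell\le|I_1|$, so that $u\ell\ge u_1n$. For $x\in I_0$ we have $\Lambda_\ell(x)\subset I$. On the event in (3.2), Lemma 3.2 gives $\mathbf P^0_I(\sigma_x=-1\mid G)\le3p_{x,\ell}$.

By (2.1) and (2.2),
$$
Z^0_{I_1}Z^+_{I_0}Z^0_{I_2}\ge Z^0_I\,\mathbf P^0_I(G)\,\big\langle e^{-2JK(E\cap I_0,\,I_0^c)}\,\big|\,G\big\rangle^0_I .
$$
Apply Jensen's inequality and use $Z^+_I\ge Z^+_{I_1}Z^+_{I_0}Z^+_{I_2}$. On the event in (3.2) this gives
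$$
X_I\le U:=X_{I_1}+X_{I_2}+\log3+6J\sum_{x\in I_0}K(\{x\},I_0^c)\,p_{x,\ell}.
$$
By the induction hypothesis and Lemma 2.1, $\mathbb EU\le(2\delta/\sqrt{600}+o(1))J\sqrt n$.

Markov's inequality and (3.2) give $\mathbb P(X_I\le6\,\mathbb EU)\ge1/6$. By (G1), $\operatorname{Var}X_I\le16\vartheta^2n$. Chebyshev's inequality then yields
$$
\mathbb EX_I\le6\,\mathbb EU+4\sqrt6\,\vartheta\sqrt n\le\big(\delta/2+o(1)\big)J\sqrt n\le\delta J\sqrt n .\qquad∎
$$

## 4. Decay of the boundary influence

In this section $K(r)=r^{-\alpha}$ with $\alpha\ge3/2$, the field is Gaussian, and $J,\vartheta>0$ are arbitrary. The upper bounds of Lemma 2.1 remain valid.

### 4.1. The loss of magnetization across scales

**Lemma 4.1.** *For $\eta\in(0,1/15]$ there is $c_\eta\in(0,1/4)$ with the following property. Let*
$$
q:=c_\eta\exp\big(-32(1+\eta)(1+5\eta)^2\varepsilon^{-2}\big).
$$
*If $r,R\in\mathbb N$ and $m(r)\ge1/(q\sqrt R)$, then $m(R^2r)\le(1-q)m(r)$.*

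*Proof.* Write $m=m(r)$, $\ell=Rr$ and $L=R^2r$, and note that $R\ge16$. Suppose that $m(L)>(1-q)m$.

Let $I=\{1,\dots,\ell\}$ and $\Lambda=\Lambda_{L/2}$. Let $\nu^\pm$ be the law of the configuration $\tau$ on $I^c$ that equals $\pm1$ outside $\Lambda$ and is sampled from $\mathbf P^\pm_{\Lambda\setminus I}$ inside. These laws do not depend on the field in $I$. Define
$$
\Sigma(h):=\frac1{2\ell}\sum_{x\in I}\Big(\nu^+\big[\langle\sigma_x\rangle^\tau_I\big]-\nu^-\big[\langle\sigma_x\rangle^\tau_I\big]\Big)\ge0 .
$$
Monotonicity gives
$$
\mathbb E\Sigma\ge m(L),\qquad \Sigma\le\bar\Sigma:=\frac1\ell\sum_{x\in I}d^r_x+\frac2R .
$$
Since $d^r_x$ and $d^r_y$ are independent for $|x-y|>2r$, we have $\operatorname{Var}\bar\Sigma\le5/R$. Using $R^{-1/2}\le qm$, we get $\mathbb E|\bar\Sigma-m|\le5qm$ and $\mathbb E(\bar\Sigma-\Sigma)\le3qm$. Hence $\mathbb P(\Sigma<(1-\eta)m)\le8q/\eta$.

Put $T=8(1+5\eta)J/\sqrt\ell$. If $c_\eta$ is small, (G3) gives $\mathbb P(\Sigma(h+t\mathbf 1_I)<(1-\eta)m)\le2\eta$ for all $|t|\le T$. Therefore
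$$
\int_{-T}^T\mathbb E\Sigma(h+t\mathbf 1_I)\,dt\ge2T(1-3\eta)m\ge(1+\eta)\frac{16Jm}{\sqrt\ell}.\tag{4.1}
$$

On the other hand, $\sum_{x\in I}\langle\sigma_x\rangle^\tau_I$ is the $t$-derivative of the logarithm of the partition function of (1.1). For $\tau^+\ge\tau^-$, the two logarithms differ by at most $J\sum_{y\notin I}K(\{y\},I)(\tau^+_y-\tau^-_y)$, for every $t$. Coupling $\nu^\pm$ monotonically, we find
$$
\int_{-T}^T\Sigma(h+t\mathbf 1_I)\,dt\le\frac J\ell\sum_{y\notin I}K(\{y\},I)\big(\nu^+[\tau_y]-\nu^-[\tau_y]\big).
$$
If $\Lambda_r(y)\subset\Lambda\setminus I$, the last factor has expectation at most $2m$, and $\sum_yK(\{y\},I)\le8\sqrt\ell$. Every other $y$ is within distance $r$ of $I$, or at distance at least $L/4$ from it. The sum of $K(\{y\},I)$ over those sites is at most $8\sqrt r+C\ell/\sqrt L\le C\sqrt{\ell/R}$, with absolute constants.

The left side of (4.1) is thus at most $(1+Cq)\,16Jm/\sqrt\ell$. This is a contradiction if $Cc_\eta<\eta$. ∎

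*Proof of the upper bound in Theorem 1.3.* Take $R=\lceil(q\kappa)^{-2}\rceil$. As long as $m(R^{2j})\ge\kappa$, Lemma 4.1 applies with $r=R^{2j}$. After at most $\lceil q^{-1}\log(1/\kappa)\rceil$ steps we reach $m\le\kappa$. Hence, for every $\kappa\in(0,1)$ and with an absolute constant $C$,
$$
\log\xi_\kappa\le Cq^{-1}\log^2\big(1/(q\kappa)\big).\tag{4.2}
$$
As $\eta$ is arbitrary, $\limsup\varepsilon^2\log\log\xi_\kappa\le32$. Together with Section 3, this proves Theorem 1.3. ∎

### 4.2. Replacing the boundary condition by a small field

In the rest of this section, constants may depend on $\alpha,J,\vartheta$. Inverting (4.2) gives
$$
m(L)\le Ce^{-c\sqrt{\log L}}.\tag{4.3}
$$
Define $\chi(\ell):=1+\sum_R\sqrt R\,m(R)$, where the sum is over the powers of two $1\le R<\ell$.

**Lemma 4.2.** *For integers $8\le\ell\le L/2$, with $\mu:=m(\ell/4)$,*
$$
m(L)\le C\mu^{3/2}\log\ell+C\big(\sqrt\mu\,\ell^{1-\alpha}+L^{1-\alpha}\big)\chi(\ell).
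$$

*Proof.* Let $I=\Lambda_\ell$. For fixed $h$, let $\tau^+\ge\tau^-$ be a monotone coupling of $\mathbf P^+_{\Lambda_L}$ and $\mathbf P^-_{\Lambda_L}$, extended by $\pm1$ outside $\Lambda_L$. Put
$$
D:=\{y:\ \ell<|y|\le3L/4,\ \tau^+_y\ne\tau^-_y\}.
$$
A site $y$ belongs to $D$ with probability at most $d^{\ell/4}_y$.

Call the pair $(\tau^+,\tau^-)$ *bad* if, for some power of two $s\le\ell+1$,
$$
\sum_{y\in D}\max(s,|y|-\ell)^{-\alpha}>\sqrt\mu\,s^{1-\alpha}.
$$
By Markov's inequality, the probability of a bad pair is at most
$$
\pi:=\mu^{-1/2}\sum_ss^{\alpha-1}\sum_{|y|>\ell}\max(s,|y|-\ell)^{-\alpha}d^{\ell/4}_y .
$$
The variable $\pi$ is independent of $d^{\ell/4}_0$, and $\mathbb E\pi\le C\sqrt\mu\log\ell$.

For $x\in I$ let $\rho_x=\ell+1-|x|$. Then $|x-y|\ge\max(\rho_x,|y|-\ell)$ for $y\notin I$. If the pair is not bad, the fields that $\tau^+$ and $\tau^-$ exert on $x$ from outside $I$ therefore differ by at most
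$$
b_x:=C_1\big(\sqrt\mu\,\rho_x^{1-\alpha}+L^{1-\alpha}\big).
$$
Set $b=0$ outside $I$, and indicate the field by a second subscript. For every pair,
$$
\langle\sigma_0\rangle^{\tau^+}_{I,h}\le\langle\sigma_0\rangle^{\tau^-}_{I,h+b}+2d^{\ell/4}_0\,\mathbf 1_{\rm bad}.
$$
We average this over the coupling. The law of $\tau^-$ is dominated by $\mathbf P^-_{\Lambda_L,h+b}$. So, with $f(h):=\langle\sigma_0\rangle^-_{\Lambda_L,h}$,
$$
\langle\sigma_0\rangle^+_{\Lambda_L,h}\le f(h+b)+2d^{\ell/4}_0\,\pi .
$$
Taking expectations,
$$
2m(L)\le\mathbb E[f(h+b)-f(h)]+C\mu^{3/2}\log\ell.\tag{4.4}
$$

We now add $b$ one shell $S_R=\{R<|x|\le2R\}$ at a time, starting from the outermost. When $S_R$ is added, the field in $\Lambda_R$ has not been shifted. Given that field, $f$ takes values in an interval of length $2d^R_0$. By (G2), the expectation of $f$ changes by at most $m(R)\|b\mathbf 1_{S_R}\|/\vartheta$.

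For $R\le\ell/4$ we have $\|b\mathbf 1_{S_R}\|\le C\sqrt R\,(\sqrt\mu\,\ell^{1-\alpha}+L^{1-\alpha})$. For the at most two remaining shells, $m(R)\le\mu$ and, because $\alpha\ge3/2$,
$$
\|b\mathbf 1_{S_R}\|\le C\sqrt{\mu\log\ell}+C\sqrt R\,L^{1-\alpha}.
$$
Finally, the three central sites contribute at most $C(\sqrt\mu\,\ell^{1-\alpha}+L^{1-\alpha})$, again by (G2). Inserting these bounds in (4.4) proves the lemma. ∎

*Proof of Theorem 1.4.* Fix $\gamma\in(0,\alpha-1)$ and $A>1/(\alpha-1-\gamma)$. For large $L$ take $\ell=\lfloor L/(\log L)^A\rfloor$. By (4.3), $\sqrt\mu\le(\ell/L)^{\alpha-1}$.

Let $Y=1+\max_{1\le n\le\ell}n^\gamma m(n)$. Then $\mu\le CY\ell^{-\gamma}$. Since $\alpha\ge3/2$, also $\ell^{1-\alpha}\chi(\ell)\le CY\ell^{-\gamma}\log\ell$. Lemma 4.2 gives, for all large $L$,
$$
L^\gamma m(L)\le CY(\ell/L)^{\alpha-1-\gamma}\log L\le Y/2 .
$$
By induction $L^\gamma m(L)$ is bounded, so $m(L)\le L^{1-\alpha+o(1)}$.

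If $\alpha>3/2$, choose $\gamma<\alpha-1$ with $\gamma>1/2$ and $3\gamma/2>\alpha-1$. Then $\chi$ is bounded, and Lemma 4.2 with $\ell=\lfloor L/2\rfloor$ gives $m(L)\le CL^{1-\alpha}$.

For the lower bound, passing from the minus to the plus boundary condition adds a nonnegative field. At the origin this field equals $4J\bar K(L+1)\ge cL^{1-\alpha}$. By monotonicity we may drop it at all other sites. While it is being added at the origin, the derivative of $\langle\sigma_0\rangle$ is $1-\langle\sigma_0\rangle^2\ge\cosh^{-2}(|h_0|+C)$. Hence $m(L)\ge cL^{1-\alpha}$. ∎

## 5. The scaling limit

We assume (H1) or (H2) and write $L=L_J$. We use only two properties of $L$: it grows at most polynomially in $J$, and $c_J:=JW(L)/(\vartheta\sqrt L)\to1$.

### 5.1. Perimeters and the action of the noise

Fix $R\in\mathbb N$. Sets are measurable subsets of $[-R,R]$, taken modulo null sets. Let $g_E(r):=|E\triangle(E+r)|$. For $a>0$ define
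$$
\mathcal P(E):=a(1-a)\int_0^\infty g_E(r)\,r^{a-2}\,dr .
$$
For $a=0$, let $\mathcal P(E)$ be the number of endpoints of $E$, or $\infty$ if $E$ is not a finite union of intervals. In both cases an interval of length $\lambda$ has $\mathcal P=2\lambda^a$.

A *lattice set* is a union of cells $((x-1)/L,x/L]$. We identify it with the corresponding subset of $\mathbb Z$ and put $\mathcal P_J(E):=P(E)/W(L)$. Below, $\delta$ runs over the negative powers of two.

**Lemma 5.1.** *Let $a'\in(a,1/2)$.*

*(a) For $r\le1$, $g_E(r)\le Cr^{1-a'}\mathcal P(E)$. For lattice sets the same holds with $\mathcal P_J$, uniformly in $J$.*

*(b) If lattice sets $E_J$ satisfy $|E_J\triangle E|\to0$, then $\liminf\mathcal P_J(E_J)\ge\mathcal P(E)$.*

*(c) If $E$ is a finite union of intervals and $E_J$ is obtained by rounding its endpoints, then $\limsup\mathcal P_J(E_J)\le\mathcal P(E)$.*

*(d) If $f_\delta$ is obtained by averaging $\mathbf 1_E$ over the cells of $\delta\mathbb Z$, then $\limsup_{\delta\to0}\int_0^1\mathcal P(\{f_\delta>t\})\,dt\le\mathcal P(E)$.*

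The proof is in Appendix A.

For a continuous function $\beta$, let $\beta_\delta$ be its affine interpolation on $\delta\mathbb Z$, and put $\beta_\delta(E):=\int_E\beta_\delta'$. Let $\omega_\beta$ be its modulus of continuity on $[-R,R]$. On the two halves of a cell of $2\delta\mathbb Z$, the function $\beta_\delta'-\beta_{2\delta}'$ takes opposite values, of modulus at most $\omega_\beta(\delta)/\delta$. Therefore
$$
|\beta_\delta(E)-\beta_{2\delta}(E)|\le\omega_\beta(\delta)\,g_E(\delta)/\delta.\tag{5.1}
$$
Since $B$ is Hölder of some order larger than $a'$, Lemma 5.1(a) and (5.1) show that the Young integral $B(E):=\lim_\delta B_\delta(E)$ exists whenever $\mathcal P(E)<\infty$. For finite unions of intervals it is the sum of the increments of $B$.

By Donsker's theorem, $B^J\Rightarrow B$. Under (H2), the local Hölder norms of $B^J$ of any order $\gamma<1/2-1/p$ are tight [La], and we can choose $a<a'<\gamma$. By Skorokhod's theorem, along a subsequence of any sequence $J\to\infty$, we may thus assume that almost surely $B^J\to B$ locally uniformly, with bounded local Hölder norms under (H2). We work along such a subsequence.

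Almost surely there is then a function $e(\delta)\to0$, independent of $J$, such that
$$
|B(E)-B_\delta(E)|\le e(\delta)\mathcal P(E),\qquad |B^J(E)-B^J_\delta(E)|\le e(\delta)\mathcal P_J(E),\tag{5.2}
$$
the second for lattice sets. The first bound, and the second under (H2), follow by summing (5.1). Under (H1), a lattice set has at most $P(E)/K(1)\le C\mathcal P_J(E)$ endpoints, and $\|B^J-B^J_\delta\|_\infty\le\omega_{B^J}(\delta)$ on $[-R,R]$. This gives the second bound in that case.

### 5.2. The ground states

Consider a domain of length $\lambda$ whose two neighbors have length at least $3\lambda/4$. Reversing it lowers the perimeter by at least
$$
2\lambda^a-4\lambda^a\big((7/4)^a-(3/4)^a\big)\ge\lambda^a/6 .\tag{5.3}
$$
For $a=0$ this is clear. For $a>0$ the domain has total interaction $2\lambda^a$, and its interaction with a half-line at distance $d$ is $(d+\lambda)^a-d^a$. On the other hand, almost surely, for every $k$ there is $\lambda_k\in(0,1/4]$ such that
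$$
|B(Q)|<|Q|^a/6\quad\text{for all intervals }Q\subset[-k-1,k+1]\text{ with }0<|Q|\le\lambda_k.\tag{5.4}
$$

**Lemma 5.2.** *Almost surely, $\mathcal E(E):=\mathcal P(E)+B(E)$ has a unique minimizer $E_R$ among the subsets of $[-R,R]$ with $\mathcal P(E)<\infty$. It is a finite union of intervals.*

*Proof.* We have $\int_0^1B(\{f_\delta>t\})\,dt=B_\delta(E)$. By Lemma 5.1(d), the infimum of $\mathcal E$ therefore equals its infimum over finite unions of intervals.

If such a union has a domain shorter than $\lambda_R$, reversing its shortest domain lowers $\mathcal E$, by (5.3) and (5.4). We may thus restrict to unions whose domains all have length at least $\lambda_R$. On this compact family $\mathcal E$ is continuous, so the infimum is attained.

For a dyadic interval $Q$, the function $t\mapsto\inf_E(\mathcal E(E)+t|E\cap Q|)$ is concave, hence differentiable for almost every $t$. Changing $t$ amounts to a Cameron–Martin shift of $B$. So the function is almost surely differentiable at $t=0$, and then all minimizers have the same value of $|E\cap Q|$. As $Q$ is arbitrary, the minimizer is unique. ∎

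Thus $s^{+,R}:=1-2\mathbf 1_{E_R}$ is the unique minimizer of $\mathcal E_R$ among the profiles equal to $+1$ outside $[-R,R]$. We define $s^{-,R}$ symmetrically.

*Proof of Proposition 1.1.*

*Comparison.* The energy is submodular: $\mathcal E_R(s\vee s')+\mathcal E_R(s\wedge s')\le\mathcal E_R(s)+\mathcal E_R(s')$. Let $s$ minimize $\mathcal E_R$ given its own exterior values, and take $s'=s^{+,R}$. Then $s\vee s^{+,R}$ is also a minimizer with plus exterior. By uniqueness and symmetry,
$$
s^{-,R}\le s\le s^{+,R}.
$$
In particular $s^{+,R}$ decreases to a limit $s^+$, and $s^{-,R}$ increases to a limit $s^-$. Every ground state lies between these limits.

*Existence.* Suppose that a domain of $s^{+,R}$ meets $[-k,k]$ and is shorter than $\lambda_k$. Move to a neighbor shorter than $3/4$ of the current domain for as long as there is one. We stop inside $[-k-1,k+1]$, at a domain whose reversal lowers the energy by (5.3) and (5.4). This is impossible.

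So the walls of $s^{+,R}$ are separated, locally uniformly in $R$. Consequently $s^+$ is a profile and the walls of $s^{+,R}$ converge to its walls. Energy differences under compactly supported modifications then pass to the limit. Hence $s^+$ is the largest ground state, and likewise $s^-$ is the smallest. Both are therefore covariant under translations.

*Uniqueness.* Let $\Phi^\pm(t)$ be the minimum of $\mathcal E_R$ with exterior $\pm1$ when $B(x)$ is replaced by $B(x)+tx$. Let $\Delta_R(t)$ be the measure of the subset of $[-R,R]$ where the two minimizers differ. We have $|\Phi^+-\Phi^-|\le2(2R)^a$, and $(\Phi^--\Phi^+)'=\Delta_R$ almost everywhere. So $\int_{\mathbb R}\Delta_R(t)\,dt\le4(2R)^a$.

The slope $(B(R)-B(-R))/(2R)$ is independent of the Brownian bridge on $[-R,R]$, and its density is at most $\sqrt{R/\pi}$. Therefore
$$
2R\;\mathbb E\big|\{s^+\ne s^-\}\cap[0,1]\big|\le\mathbb E\Delta_R(0)\le4(2R)^a\sqrt{R/\pi}=o(R).
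$$
This gives $s^+=s^-=:s^{(a)}$.

*The last claim.* Let $a>0$, and choose $\lambda<1$ with $2\lambda^a<\gamma/3$. With positive probability, $B$ stays within $\gamma/20$ on $[-1,1]$ of the piecewise affine path that rises by $2\gamma$ on $[-1,0]$, falls by $\gamma/2$ on $[0,\lambda]$, and rises by $2\gamma$ on $[\lambda,1]$.

On this event, a descending stretch that meets $[0,\lambda]$ must lie in $[-1,1]$, because it contains no rise larger than $\gamma$. But $B$ has no drop of size $\gamma$ there. So the Neveu–Pitman profile is $+1$ on $[0,\lambda]$. A profile equal to $+1$ on $[0,\lambda]$ is not a ground state, since reversing that interval changes the energy by at most $2\lambda^a+B(\lambda)<0$. ∎

### 5.3. Proof of Theorem 1.2

Consider the plus boundary condition on $\Lambda=\{-RL+1,\dots,RL\}$. A lattice set has weight $\exp(-2\vartheta\sqrt L\,\mathcal F_J(E))$, where
$$
\mathcal F_J(E):=c_J\mathcal P_J(E)+B^J(E).
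$$
By (5.2), $\mathcal F_J\ge\frac12\mathcal P_J-C$ for large $J$. By Lemma 5.1(c), $\limsup_J\min\mathcal F_J\le\mathcal E(E_R)$.

Suppose that $\mathcal F_J(E_J)-\min\mathcal F_J\to0$ along a subsequence. Then $\mathcal P_J(E_J)$ is bounded. By Lemma 5.1(a) and the Kolmogorov–Riesz theorem, a further subsequence converges in measure to a set $E$. Lemma 5.1(b) and (5.2) give $\mathcal P(E)<\infty$, $B^J(E_J)\to B(E)$ and $\mathcal E(E)\le\mathcal E(E_R)$. So $E=E_R$.

It follows that for each $\eta>0$ there is $c>0$ such that, for large $J$,
$$
|E\triangle E_R|\ge\eta\quad\Longrightarrow\quad\mathcal F_J(E)-\min\mathcal F_J\ge c\,\big(1+\mathcal P_J(E)\big).
$$
Now $P(E)$ is at least $K(1)$ times the number of walls. Hence
$$
\mathbf P^+_\Lambda\big(|E\triangle E_R|\ge\eta\big)\le e^{-cJW(L)}\big(1+e^{-cJK(1)}\big)^{2RL+1}\longrightarrow0 .
$$
The same argument applies to the minus boundary condition.

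The restriction to $\Lambda$ of any infinite volume Gibbs measure $\mathbf P$ lies between $\mathbf P^-_\Lambda$ and $\mathbf P^+_\Lambda$. So, for $k\le R$,
$$
\limsup_J\,\sup_{\mathbf P}\,\Big\langle\int_{-k}^k|\sigma^J-s^{(a)}|\Big\rangle_{\mathbf P}\le\int_{-k}^k\big(s^{+,R}-s^{-,R}\big).\tag{5.5}
$$
The right side vanishes as $R\to\infty$. This proves (i).

Let now $a=0$. Let $\sigma'$ be sampled from the nearest neighbor chain with coupling $\Gamma_J/2=JW(L)$ and the same field. The argument above applies to this chain with the same $L$, $c_J$ and $B^J$. By (5.5) for the two chains, the expected fraction of sites $x\in\{1,\dots,L\}$ with $\sigma_x\ne\sigma'_x$ tends to zero, under both $\mathbf P^+$ and $\mathbf P^-$. By (1.2), the same holds for the fraction of sites with $\sigma'_x\ne s^{(F)}_x$. Stationarity gives $D_J\to0$.

Finally, for $r<x\le N-r$, the probability of $\{\sigma_x\ne s^{(F)}_x\}$ under $\mathbf P^\tau_{\{1,\dots,N\}}$ is at most $\max_\pm\mathbf P^\pm_{\Lambda_r(x)}(\sigma_x\ne s^{(F)}_x)$. Apply the ergodic theorem and let $r\to\infty$. This completes the proof of (ii). ∎

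## Appendix A. Perimeter estimates

*Proof of Lemma 5.1.* Write $g=g_E$ and $G(\rho)=\sup_{r\le\rho}g(r)$. The triangle inequality gives $g(r+r')\le g(r)+g(r')$ and $g(r)\le g(r+r')+g(r')$. Averaging the second inequality over $r'\in[\rho,2\rho]$, and iterating the first, we obtain
$$
G(\rho)\le\frac2\rho\int_\rho^{3\rho}g,\qquad g(r)\le\frac{2r}\rho\,G(\rho)\quad\text{for }\rho\le r.\tag{A.1}
$$
For a lattice set put $\hat g(k)=Lg(k/L)$. This counts the pairs $\{x,x+k\}$ with exactly one point in $E$, so $P(E)=\sum_kK(k)\hat g(k)$. The bounds (A.1) hold for $\hat g$ at integer arguments, with a sum in place of the integral.

*(a)* For $a>0$, (A.1) gives $g(r)\le Cr^{1-a}\mathcal P(E)$. For $a=0$, $g(r)\le r\mathcal P(E)$.

For lattice sets we claim that $\hat g(k)\le CkP(E)/W(k)$. Under (H1) this follows from $\hat g(k)\le k\hat g(1)\le kP(E)/K(1)$. Under (H2), (A.1) gives for integers $\rho\le k$
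$$
\sum_{j=\rho}^{3\rho}K(j)\hat g(j)\ge c\rho^a\,\hat g(k)/k ,
$$
and we sum over the powers of four $\rho\le k$.

Since $g$ is affine between the points of $L^{-1}\mathbb Z$, we get $g(r)\le CrP(E)/W(\lceil rL\rceil)$. It remains to note that $W(L)\le Cr^{-a'}W(\lceil rL\rceil)$ for $r\le1$.

*(b) and (c) for $a>0$.* We have
$$
\mathcal P_J(E_J)=\int_0^\infty g_{E_J}\Big(\frac{\lceil rL\rceil}L\Big)\frac{L^2K(\lceil rL\rceil)}{W(L)}\,dr .
$$
Since $W(L)\sim L^a/(a(1-a))$, the integrand converges to $a(1-a)g_E(r)r^{a-2}$. Fatou's lemma gives (b). In case (c) the integrand is at most $C\min(r^{a-1},r^{a-2})$, so dominated convergence applies.

*(b) and (c) for $a=0$.* If $E$ has $n$ endpoints, then $P(E_J)\le nW(4RL)\sim nW(L)$, which is (c).

For (b), let $n\le\mathcal P(E)$ be finite and let $\eta>0$. By Lebesgue's density theorem, there are $n+1$ ordered disjoint intervals, of a common length $\lambda$, in which the density of $E$ is alternately within $\eta$ of $0$ and of $1$. For large $J$ the same holds for $E_J$ with $2\eta$.

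For each $k\le\lambda L/4$, each of these intervals then contains a window of $k$ cells in which the same holds with $4\eta$. Slide a window of $k$ cells from left to right. The number of its cells that belong to $E_J$ has total variation $\hat g(k)$, so $\hat g(k)\ge(1-8\eta)nk$. Since $\sum_{k\le\lambda L/4}kK(k)\sim W(L)$, (b) follows.

*(d)* We may assume $\mathcal P(E)<\infty$. For $a=0$, averaging does not increase the total variation.

Let $a>0$ and put $g_\delta(r)=\|f_\delta-f_\delta(\cdot-r)\|_1$. This equals $\int_0^1g_{\{f_\delta>t\}}(r)\,dt$. Since $\|f_\delta-\mathbf 1_E\|_1\le2G(\delta)$, we have $g_\delta(r)\le g(r)+4G(\delta)$. The total variation of $f_\delta$ is at most $g(\delta)/\delta$, so also $g_\delta(r)\le rG(\delta)/\delta$. Using the first bound for $r\ge\delta$ and the second for $r<\delta$,
$$
\int_0^1\mathcal P(\{f_\delta>t\})\,dt\le\mathcal P(E)+C\delta^{a-1}G(\delta).
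$$
By (A.1), the last term is at most $C\int_\delta^{3\delta}g(r)r^{a-2}\,dr$, which tends to zero. ∎
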